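\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Ep}{E_2^{(p)}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ord}{\operatorname{ord}}
\DeclareMathOperator*{\Res}{Res}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title{Theta lifts and magnetic modular forms}
\author{Claude}
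\date{Autonomous unpublished manuscript}

\begin{abstract}
A meromorphic modular form is called magnetic if its $n$-th Fourier coefficient is divisible by $n$. Apart from derivatives, the basic examples are regularized theta lifts, whose poles are CM points. We prove a converse in every weight $\kappa\geq 2$ and every level: up to derivatives, all poles of a magnetic form are CM points. If the weight is $2k$ and the $n$-th coefficient is divisible by $n^{k-1}$, then the principal parts are those which occur in the Shimura lift. The main step is a transcendence theorem. We show that the value of the $p$-adic Eisenstein series $E_2$ at an ordinary elliptic curve over $\overline{\Q}$ is transcendental unless the curve has complex multiplication.
\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{sec:intro}

In \cite{BKV}, Bringmann, Kane, and Viazovska used regularized theta lifts to construct modular objects whose singularities are governed by binary quadratic forms. They start from Zagier's \cite{Zagier} cusp form, the sum of $Q(\tau,1)^{-k}$ over the integral forms $Q$ of a fixed positive discriminant. Its companion in weight $2-2k$ jumps by a multiple of $Q(\tau,1)^{k-1}$ across the geodesic attached to $Q$. For negative discriminants, CM points take the place of the geodesics. If $k\geq 2$ and $\cA$ is an $\SL_2(\Z)$-class of positive definite integral forms, then
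\[
f_{k,\cA}(\tau):=\sum_{Q\in\cA}Q(\tau,1)^{-k}
\]
is a meromorphic modular form of weight $2k$ which vanishes at $i\infty$ (see \cite{Bengoechea}). By Theorem 14.3 of Borcherds \cite{Borcherds}, the regularized Shimura lift of a weakly holomorphic form has poles of exactly this shape.

In this paper, we show that singularities of this kind are forced by a divisibility property of the Fourier coefficients. This property was discovered by Broadhurst and Zudilin \cite{BZ} in a weight $4$ form coming from a problem in electromagnetism. Li and Neururer \cite{LN} proved it by recognizing that form as a theta lift. In the same way, Pa\c{s}ol and Zudilin \cite{PZ} showed that the $n$-th coefficient of $\Delta/E_4^2$ is divisible by $n$ and that of $E_6\Delta/E_4^3$ by $n^2$. L\"obrich and Schwagenscheidt \cite{LS} then found infinite families among the linear combinations of the $f_{k,\cA}$. It is natural to ask whether complex multiplication is always behind this phenomenon. B\"onisch, Duhr, and Maggio \cite{BDM} have collected further examples and formulated conjectures in this direction.

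To make the question precise, let $F$ be a meromorphic modular form of integral weight $\kappa\geq 2$ on a congruence subgroup. Write $q:=e^{2\pi i\tau}$ and $F=\sum_n a(n)q^{n/h}$ near $i\infty$. For an integer $\delta\geq1$, we call $F$ \emph{magnetic of depth $\delta$} if there are a number field $K$ and an integer $S\geq 1$ such that
\[
a(n)\in n^{\delta}\,\OO_K[1/S]\qquad\text{for every }n\in\Z .
\]
There are trivial examples. Set $\theta:=q\frac{d}{dq}$, and let $G$ be any meromorphic modular form of weight $2-\kappa$ with coefficients in a number field. By Bol's identity, $\theta^{\kappa-1}G$ is modular of weight $\kappa$, and it is magnetic of depth $\kappa-1$. To discard these examples, we attach to $\tau_0\in\HH$ the \emph{residue polynomial}
\[
R_{F,\tau_0}(X):=\Res_{\tau=\tau_0}F(\tau)(\tau-X)^{\kappa-2}\,d\tau
\]
(see \cite{BF} for the cohomological setting). It records the terms of order $-1,\dots,1-\kappa$ in the Laurent expansion of $F$ at $\tau_0$, and so it vanishes for the trivial examples. If $F$ has a pole of order $m$ with $1\leq m<\kappa$, then
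\begin{equation}\label{eqn:ordR}
R_{F,\tau_0}\neq 0\qquad\text{and}\qquad \ord_{X=\tau_0}R_{F,\tau_0}=\kappa-1-m.
\end{equation}

\begin{theorem}\label{thm:poles}
Suppose that $F$ is magnetic of weight $\kappa\geq2$ and depth $\delta\geq 1$, and that $R_{F,\tau_0}\neq0$.
\begin{enumerate}
\item The point $\tau_0$ is a CM point, i.e., $Q(\tau_0,1)=0$ for a positive definite integral binary quadratic form $Q$.
\item The polynomial $R_{F,\tau_0}(X)$ is divisible by $Q(X,1)^{\delta}$.
\end{enumerate}
\end{theorem}

\begin{remarks}
\leavevmode
\begin{enumerate}
\item By \eqref{eqn:ordR}, every pole of order less than $\kappa$ of a magnetic form is a CM point.
\item Part (2) shows that $\delta\leq\frac{\kappa}{2}-1$ unless all residue polynomials vanish. The examples above attain this bound.
\item For part (1), the divisibility is only needed at one sufficiently large prime at which the elliptic curve attached to $\tau_0$ has ordinary reduction.
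\end{enumerate}
\end{remarks}

In the extremal depth, Theorem \ref{thm:poles} leaves room only for the singularities of the Shimura lift. We state this for the full modular group.

\begin{theorem}\label{thm:converse}
Suppose that $k\geq2$ and that $F$ is magnetic of weight $2k$ and depth $k-1$ on $\SL_2(\Z)$. Then
\[
F=\sum_{\cA}c_{\cA}f_{k,\cA}+\theta^{2k-1}G+g,
\]
where the sum is finite, $c_{\cA}\in\C$, $G$ is a meromorphic modular form of weight $2-2k$, and $g$ is weakly holomorphic. If $F$ is holomorphic at $i\infty$ and its poles have order less than $2k$, then one may take $G=0$ and $g\in S_{2k}$.
\end{theorem}

\begin{remark}
For $2k\in\{4,6,8,10,14\}$, the last statement says that $F$ is a linear combination of the $f_{k,\cA}$. Our results concern the poles only. We do not determine which $g$ can occur, and we do not claim that $F$ is itself a theta lift. Showing that $\Delta$ is not magnetic would already prove that it has infinitely many ordinary primes.
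\end{remark}

We deduce Theorem \ref{thm:poles} (1) from a transcendence result. Fix an embedding $\overline{\Q}\subset\C_p$. Let $E\colon y^2=x^3+Ax+B$ be an elliptic curve over $\overline{\Q}$ with good ordinary reduction, and let $\omega=\frac{dx}{2y}$. The unit root eigenline of Frobenius in the de Rham cohomology of $E$ over $\C_p$ is spanned by the class of
\begin{equation}\label{eqn:unitroot}
\left(x-\tfrac{1}{12}\Ep(E,\omega)\right)\omega
\end{equation}
for a unique number $\Ep(E,\omega)\in\C_p$. Katz \cite{KatzAntwerp} showed that this is the value at $(E,\omega)$ of the $p$-adic modular form $E_2=1-24\sum_{n\geq1}\sigma_1(n)q^n$. It is algebraic if $E$ has complex multiplication. The question whether the algebraicity of $E_2$ characterizes complex multiplication goes back to Katz \cite{KatzEis}.

\begin{theorem}\label{thm:trans}
Suppose that $p$ is any prime and that $E/\overline{\Q}$ has good ordinary reduction and no complex multiplication. Then $\Ep(E,\omega)$ is transcendental.
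\end{theorem}

\begin{remarks}
\leavevmode
\begin{enumerate}
\item This is a $p$-adic analogue of Schneider's theorem on the ratio of a quasi-period to a period. Bertrand \cite{Bertrand} proved the corresponding statement for Tate curves. To our knowledge, the case of good reduction was open. Algebraicity criteria such as that of Bost \cite{Bost} need information at most primes, whereas Theorem \ref{thm:trans} concerns a single prime.
\item It follows that the constant which defines the $p$-adic sigma function of such a curve (see \cite{MST}) is transcendental.
\end{enumerate}
\end{remarks}

We briefly describe the proof of Theorem \ref{thm:trans}. If $\Ep$ is algebraic at $E$, then it is algebraic at every isogenous curve. As in \cite{BDGP} and \cite{Nesterenko}, we construct an auxiliary polynomial in Eisenstein series. It is $p$-adically small at one of these curves if it vanishes at others with the same reduction. Such coincidences are rare: for a suitable prime $\ell$, two of the $\ell+1$ neighbors of $E$ have the same reduction as $E$. However, if $E$ is given the weight $\sqrt{\ell}$ and each neighbor the weight $1$, then they yield a gain by the factor $1+2/\sqrt{\ell}$. The product of these factors over the primes dividing $L$ can be made much larger than $\log L$, which is the loss coming from heights. The weights are modeled on those used for large GCD sums \cite{Gal,BS}.

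The necessary facts on quasimodular and $p$-adic modular forms are collected in Section \ref{sec:basic}, and Theorem \ref{thm:trans} is proved in Section \ref{sec:trans}. We study a pole of a magnetic form at ordinary primes in Section \ref{sec:ordinary} and at supersingular primes in Section \ref{sec:super}. Theorems \ref{thm:poles} and \ref{thm:converse} are deduced in Section \ref{sec:proofs}.

\section{Basic facts on quasimodular and $p$-adic modular forms}\label{sec:basic}

In this section, $N\geq1$ and $K\subset\C$ is a number field containing the $N$-th roots of unity. Let $M$ be the graded ring of holomorphic modular forms on $\Gamma_1(N)$ with coefficients in $K$. The ring $\widetilde M:=M[E_2]$ of quasimodular forms is a polynomial ring over $M$. The derivation $\theta$ acts on it by
\begin{equation}\label{eqn:Ramanujan}
\theta E_2=\frac{E_2^2-E_4}{12},\qquad \theta f=\partial f+\frac{\kappa}{12}E_2f,
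\end{equation}
where $f\in M$ has weight $\kappa$ and its Serre derivative $\partial f\in M$ has weight $\kappa+2$. We regard $f$ as a function of pairs $(E,\omega)$, omitting the level structure from the notation, so that $f(E,c\omega)=c^{-\kappa}f(E,\omega)$.

\subsection{Taylor expansions}\label{sec:taylor}
Let $(E,\omega)$ be defined over $K$, together with its level structure, and let $\tau_0\in\HH$ be a corresponding point. There is an $\Omega\in\C^\times$ with $f(E,\omega)=\Omega^{\kappa}f(\tau_0)$ for all $f\in M$ of weight $\kappa$. For $e$ in any field containing $K$, let $f\mapsto f|_e$ be the homomorphism on $\widetilde M$ which evaluates $M$ at $(E,\omega)$ and sends $E_2$ to $e$. Then
\[
\TT_ef(u):=\sum_{n\geq0}(\theta^nf)|_e\,\frac{u^n}{n!}
\]
defines a ring homomorphism which turns $\theta$ into $\frac{d}{du}$. For $e_0:=\Omega^2E_2(\tau_0)$ and $f$ of weight $\kappa$, Taylor's formula reads
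\begin{equation}\label{eqn:Taylor}
\TT_{e_0}f(u)=\Omega^{\kappa}f\left(\tau_0+\frac{\Omega^2u}{2\pi i}\right).
\end{equation}

\begin{lemma}\label{lem:shift}
If $f\in M$ has weight $\kappa$, then
\[
\TT_{e+12s}f(u)=(1-su)^{-\kappa}\,\TT_ef\left(\frac{u}{1-su}\right).
\]
In particular, $\ord_{u=0}\TT_ef=\ord_{\tau=\tau_0}f$ for every $e$.
\end{lemma}

\begin{proof}
The right-hand side defines a ring homomorphism on $M$. Extend it to $\widetilde M$ by
\[
E_2\longmapsto(1-su)^{-2}\,\TT_eE_2\left(\frac{u}{1-su}\right)+\frac{12s}{1-su}.
\]
Differentiating and using \eqref{eqn:Ramanujan}, we see that this homomorphism turns $\theta$ into $\frac d{du}$. At $u=0$ it equals $f\mapsto f|_{e+12s}$, and so it is $\TT_{e+12s}$. Thus the order of vanishing does not depend on $e$, and it is given by \eqref{eqn:Taylor}.
\end{proof}

Consequently, $\TT_e$ extends to meromorphic modular forms defined over $K$, and both \eqref{eqn:Taylor} and Lemma \ref{lem:shift} remain valid for them.

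We also need a multiplicity estimate in level one. Let $z=(z_2,z_4,z_6)\in\overline{\Q}^3$ satisfy $z_4^3\neq z_6^2$. For $P\in\Q[E_2,E_4,E_6]$, let $\ord_zP$ be the least $n$ with $(\theta^nP)(z)\neq0$. Since $(z_4,z_6)$ is the value of $(E_4,E_6)$ at some pair $(E,\omega)$, this is the order of vanishing of $\TT_{z_2}P$. The next lemma is proved by a standard argument with resultants.

\begin{lemma}\label{lem:zero}
If $P\neq0$ is homogeneous of weight $w$, then $\ord_zP\leq w^2$.
\end{lemma}

\begin{proof}
Since $\ord_z$ is additive, we may assume that $P$ is irreducible. A nonzero modular form of weight $w$ has order at most $w/4$ at $z$, by Lemma \ref{lem:shift} and the valence formula. We may therefore assume that $P$ involves $E_2$.

Then $P$ does not divide $\theta P$. Indeed, otherwise $\theta P=cE_2P$ for a constant $c$, which must be the order of $P$ at $q=0$. As $\theta\Delta=E_2\Delta$, it would follow that $P$ is a constant multiple of $\Delta^c$. Hence the resultant of $P$ and $\theta P$ with respect to $E_2$ is a nonzero modular form. It has weight at most $w(w+2)/2$ and lies in the ideal $(P,\theta P)$. This yields $\ord_zP-1\leq w(w+2)/8$, which suffices because $w\geq2$.
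\end{proof}

\subsection{Serre--Tate expansions}
Let $p\nmid N$, and let $\p$ be the prime of $K$ determined by $\overline{\Q}\subset\C_p$. Denote by $\OO\subset\C_p$ the ring of integers of the completed maximal unramified extension of $K_\p$. Let $v$ be its valuation, normalized so that $v=\ord_\p$ on $K$. The following results are due to Katz; see \cite{KatzHigher}, Chapters V and VIII of \cite{KatzEis}, and Section 4.3 of \cite{KatzST}.

\begin{theorem}[Katz]\label{thm:Katz}
Let $\overline E$ be an ordinary elliptic curve with level structure over $\overline{\F}_p$. Its universal deformation $E_T$ over $\OO[[T]]$, where $1+T$ is a Serre--Tate coordinate, has a generator $\omega_T$ of its invariant differentials with the following properties.
\begin{enumerate}
\item There is a $K$-algebra homomorphism $f\mapsto f^\sharp$ from $\widetilde M$ to $\OO[[T]][1/p]$ such that $f^\sharp(T)=f(E_T,\omega_T)$ for homogeneous $f\in M$ and $E_2^\sharp(T)=\Ep(E_T,\omega_T)$. It satisfies
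\[
(\theta f)^\sharp=(1+T)\frac{d}{dT}f^\sharp .
\]
\item If $f\in\widetilde M$, not necessarily homogeneous, has $\p$-integral Fourier coefficients, then $f^\sharp\in\OO[[T]]$.
\end{enumerate}
Moreover, if the curve $E$ of Section \ref{sec:taylor} has complex multiplication and ordinary reduction, then
\begin{equation}\label{eqn:CMvalue}
\Ep(E,\omega)=e^*:=\Omega^2\left(E_2(\tau_0)-\frac{3}{\pi\operatorname{Im}\tau_0}\right)\in\overline{\Q}.
\end{equation}
\end{theorem}

\subsection{Isogenies}
Let $E\colon y^2=x^3+Ax+B$ and $\omega=\frac{dx}{2y}$, so that $E_4(E,\omega)=-48A$ and $E_6(E,\omega)=864B$. Let $C\subset E$ be a subgroup of odd order $n$, and let $\omega'$ be the differential on $E/C$ which pulls back to $\omega$. V\'elu's formulas \cite{Velu} give the coefficients of the Weierstrass equation of $(E/C,\omega')$ as
\begin{equation}\label{eqn:Velu}
A'=A-5\sum_{P}\left(3x(P)^2+A\right),\qquad B'=B-7\sum_{P}\left(5x(P)^3+3Ax(P)+2B\right),
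\end{equation}
where $P$ runs through $C\setminus\{0\}$. The coordinate $x'$ pulls back to $x+\sum_P(x(\,\cdot+P)-x(P))$. Translations act trivially on cohomology, and so the class of $x'\omega'$ pulls back to that of $(nx-\sum_Px(P))\omega$. Since isogenies respect unit root lines, \eqref{eqn:unitroot} gives
\begin{equation}\label{eqn:E2isog}
\Ep(E/C,\omega')=n\Ep(E,\omega)-12\sum_Px(P)
\end{equation}
whenever $E$ has ordinary reduction.

\section{Transcendence of the $p$-adic Eisenstein series}\label{sec:trans}

In this section we take $N=1$. Let $E/K$ be a curve without complex multiplication which has good ordinary reduction $\overline E/\overline{\F}_p$ at $\p$. Then $\End(\overline E)$ is an imaginary quadratic order. The primes $\ell$ which split completely in its ring class field have positive density. Apart from finitely many, they can be written as $\ell=\alpha_\ell\overline{\alpha}_\ell$ with $\alpha_\ell\in\End(\overline E)$, where $\ker\alpha_\ell$ and $\ker\overline{\alpha}_\ell$ are distinct subgroups of order $\ell$.

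Let $L$ be the product of all such primes with $\ell_0<\ell\leq Y$. Here $Y$ is a large parameter, and $\ell_0>p$ is fixed so large that $\Gal(\overline{\Q}/K)$ surjects onto the automorphism group of $E[L]$ for every $Y$. This is possible by Serre's open image theorem \cite{Serre72}. Set
\[
\Pi:=\prod_{\ell\mid L}\left(1+\frac{2}{\sqrt\ell}\right).
\]
We have $\log\Pi\gg\sqrt Y/\log Y$ and $\log L\ll Y$, and hence
\begin{equation}\label{eqn:gain}
\frac{\Pi}{\log L}\longrightarrow\infty\qquad\text{as }Y\to\infty.
\end{equation}

For $n\mid L$, let $\CC_n$ be the set of subgroups of $E$ of order $n$, and let $\CC$ be the union of the $\CC_n$. These subgroups are cyclic, and each $\CC_n$ is a single Galois orbit over $K$. They are defined over $\OO$, and reduction identifies them with the corresponding subgroups of $\overline E$. We give $C\in\CC_n$ the weight
\[
\phi(C):=\sqrt{L/n}.
\]

\begin{lemma}\label{lem:collide}
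There is an equivalence relation $\sim$ on $\CC$ such that $\overline E/C\cong\overline E/C'$ whenever $C\sim C'$, and such that for every $n\mid L$
\[
\sum_{C\in\CC_n}\ \sum_{C'\sim C}\phi(C')\geq\Pi\sum_{C\in\CC_n}\phi(C).
\]
\end{lemma}

\begin{proof}
Write $C=\bigoplus_{\ell\mid L}C_\ell$. Call $C_\ell$ \emph{horizontal} if it is one of $0$, $\ker\alpha_\ell$, and $\ker\overline\alpha_\ell$, and \emph{vertical} otherwise. Let $I(C)$ be the set of $\ell$ for which $C_\ell$ is vertical, and let $C^{\mathrm v}$ be the sum of these components. Then $C=C^{\mathrm v}\oplus\ker\gamma_C$, where $\gamma_C$ is a product of one factor $1$, $\alpha_\ell$, or $\overline\alpha_\ell$ for each $\ell\notin I(C)$. The endomorphism $\gamma_C$ induces an isomorphism $\overline E/C\cong\overline E/\gamma_C(C^{\mathrm v})$. We declare $C\sim C'$ if $\gamma_C(C^{\mathrm v})=\gamma_{C'}(C'^{\,\mathrm v})$.

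For $\ell\in I(C)$, the endomorphism $\gamma_C$ is bijective on $\overline E[\ell]$ and commutes with $\alpha_\ell$ and $\overline\alpha_\ell$. It therefore permutes the vertical subgroups of order $\ell$. It follows that all $C'\sim C$ satisfy $I(C')=I(C)$, and that there is exactly one of them for each choice of horizontal components at the primes outside $I(C)$. Thus
\[
\sum_{C'\sim C}\phi(C')=\prod_{\ell\notin I(C)}\left(\sqrt\ell+2\right).
\]
Among the subgroups of order $\ell$, two are horizontal and $\ell-1$ are vertical. Summing over $C\in\CC_n$ hence gives
\[
\prod_{\ell\mid L/n}\left(\sqrt\ell+2\right)\prod_{\ell\mid n}\left(\ell+2\sqrt\ell+3\right),
\qquad\text{while}\qquad
\sum_{C\in\CC_n}\phi(C)=\prod_{\ell\mid L/n}\sqrt\ell\ \prod_{\ell\mid n}(\ell+1).
\]
For each $\ell$, the quotient of the corresponding factors is at least $1+2/\sqrt\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trans}]
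Assume that $\lambda:=\Ep(E,\omega)$ is algebraic. After enlarging $K$ and rescaling $\omega$, we may suppose that $E/K$ has good reduction at $\p$ and that $A,B,\lambda\in\OO_K$. Implied constants below depend on these data, but not on $Y$.

We first attach an algebraic point to each $C\in\CC$. Let $\omega_C$ be the differential on $E/C$ which pulls back to $\omega/L$, and set
\[
z_C:=\left(\Ep(E/C,\omega_C),\ E_4(E/C,\omega_C),\ E_6(E/C,\omega_C)\right).
\]
If $x_0$ is the $x$-coordinate of a nonzero point of $E[L]$, then $L^2x_0$ is an algebraic integer, by the shape of the division polynomials. All conjugates of $x_0$ are $O(L^2)$, as they are division values of $\wp$-functions. By \eqref{eqn:Velu} and \eqref{eqn:E2isog}, the coordinates of $z_C$ are therefore algebraic integers whose conjugates are bounded by $L^{O(1)}$. The same formulas show that $\sigma(z_C)=z_{\sigma(C)}$ for $\sigma\in\Gal(\overline{\Q}/K)$.

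We next construct an auxiliary polynomial of weight $w:=4L^6$. The derivation $12\theta$ preserves $\Z[E_2,E_4,E_6]$. On a polynomial of weight $w'$, it multiplies the sum of the absolute values of the coefficients by at most $2w'$. Consider the conditions
\begin{equation}\label{eqn:aux}
\left((12\theta)^nP\right)(z_0)=0\qquad\left(0\leq n<w^{3/2}\right)
\end{equation}
on a polynomial $P\in\Z[E_2,E_4,E_6]$ of weight $w$, where $z_0$ belongs to the trivial subgroup. In an integral basis of $K$, they become $O(w^{3/2})$ linear equations with integer coefficients of size $\exp(O(w^{3/2}\log w))$. There are $\gg w^2$ unknowns. For large $Y$, Siegel's lemma provides a solution $P\neq0$ with coefficients of size $\exp(O(w\log w))$.

For $C\in\CC$, define
\[
\mu(C):=\ord_{z_C}P,\qquad\beta_C:=\left((12\theta)^{\mu(C)}P\right)(z_C)\neq0.
\]
We have $\mu(0)\geq w^{3/2}$ by \eqref{eqn:aux}, and $\mu(C)\leq w^2$ by Lemma \ref{lem:zero}. In particular, $\log(w+2\mu(C))\ll\log L$. The bounds above thus show that $\beta_C$ is an algebraic integer whose conjugates are at most $\exp(O((w+\mu(C))\log L))$. Since $\CC_n$ is a Galois orbit, $\mu$ is constant on $\CC_n$, and $\prod_{C\in\CC_n}\beta_C$ is a nonzero element of $\OO_K$. Taking its norm to $\Q$, we obtain
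\begin{equation}\label{eqn:upper}
\sum_{C\in\CC_n}v(\beta_C)\ll\log L\sum_{C\in\CC_n}\left(w+\mu(C)\right).
\end{equation}

We now bound $v(\beta_C)$ from below. The curves $E/C'$ with $C'\sim C$ are deformations over $\OO$ of one ordinary curve, to which we apply Theorem \ref{thm:Katz}. Let $T_{C'}$ be their parameters, which lie in the maximal ideal of $\OO$. Because $E$ has no complex multiplication, its quotients by distinct cyclic subgroups are not isomorphic, and so the $T_{C'}$ are distinct. Our Weierstrass equation is integral and $p\nmid L$, so that $\omega_{T_{C'}}=c_{C'}\omega_{C'}$ with $0\neq c_{C'}\in\OO$. For every $n\geq 0$, we then have
\[
(\theta^nP)(z_{C'})=c_{C'}^{\,w+2n}\left[\left((1+T)\frac{d}{dT}\right)^nP^\sharp\right]_{T=T_{C'}}.
\]
Hence $P^\sharp\in\OO[[T]]$ vanishes to order $\mu(C')$ at $T_{C'}$. It is therefore divisible in $\OO[[T]]$ by $\prod_{C'\sim C}(T-T_{C'})^{\mu(C')}$. Differentiating $\mu(C)$ times at $T_C$ and using $v(T_C-T_{C'})\geq1$ gives
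\begin{equation}\label{eqn:lower}
v(\beta_C)+\mu(C)\geq\sum_{C'\sim C}\mu(C').
\end{equation}

Finally, we compare the two bounds. Put $\Sigma:=\sum_{C\in\CC}\phi(C)\mu(C)$. As $\mu$ is constant on each $\CC_n$, Lemma \ref{lem:collide} yields
\[
\Pi\,\Sigma\leq\sum_{C\in\CC}\mu(C)\sum_{C'\sim C}\phi(C')=\sum_{C\in\CC}\phi(C)\sum_{C'\sim C}\mu(C').
\]
The function $\phi$ is also constant on each $\CC_n$, and $\sum_C\phi(C)=\prod_{\ell\mid L}(\ell+1+\sqrt\ell)\leq L^2$. Thus \eqref{eqn:lower} and \eqref{eqn:upper} imply that
\[
\Pi\,\Sigma\ll\left(\Sigma+wL^2\right)\log L .
\]
By \eqref{eqn:gain}, this forces $\Sigma\leq wL^2$ for large $Y$. On the other hand, $\Sigma\geq\mu(0)\geq w^{3/2}=2wL^3$, a contradiction.
\end{proof}

\section{Poles at ordinary primes}\label{sec:ordinary}

In this section and the next, $F$ is magnetic of weight $\kappa\geq2$ and depth $\delta\leq\kappa-1$ on $\Gamma_1(N)$, where $N\geq5$, and $\tau_0$ is a pole of $F$. Since $F$ has coefficients in $K$, it is defined over $K$. We may hence write $F=f/h$ with $f\in M$ and $h=\Delta^dH(j)\in M$, where $H\in K[X]$ is monic. In particular, $j(\tau_0)$ is algebraic. Enlarging $K$, we attach a pair $(E,\omega)$ over $K$ to $\tau_0$ as in Section \ref{sec:taylor}.

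Define $\rho(e):=\Res_{u=0}\TT_eF(u)\,du$. Lemma \ref{lem:shift} and the substitution $u\mapsto u/(1+su)$ give
\begin{equation}\label{eqn:rho}
\rho(e+12s)=\Res_{u=0}\TT_eF(u)(1+su)^{\kappa-2}\,du .
\end{equation}
Taking $e=0$, we see that $\rho$ is a polynomial with coefficients in $K$. Taking $e=e_0$ and using \eqref{eqn:Taylor}, we find a constant $c\neq0$ with
\[
\rho(e_0+12s)=c\,s^{\kappa-2}R_{F,\tau_0}\left(\tau_0-\frac{\Omega^2}{2\pi is}\right).
\]
If $e_0+12s$ is the complex number $e^*$ defined in \eqref{eqn:CMvalue}, then the argument on the right is $\overline{\tau_0}$. Therefore
\begin{equation}\label{eqn:rhoR}
\rho\neq0\iff R_{F,\tau_0}\neq0,\qquad\text{and}\qquad\ord_{e=e^*}\rho=\ord_{X=\overline{\tau_0}}R_{F,\tau_0}.
\end{equation}

\begin{proposition}\label{prop:ordinary}
For all but finitely many primes $\p$ at which $E$ has good ordinary reduction, $\rho$ vanishes to order at least $\delta$ at $\Ep(E,\omega)$.
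\end{proposition}

\begin{proof}
After excluding finitely many primes, we may assume that $p\nmid NS$, that $H$ is $\p$-integral, and that distinct zeros of $h$ on $Y_1(N)$ have distinct reductions. We apply Theorem \ref{thm:Katz} to the reduction of $E$. Let $T_0$ be the parameter of $E$, and put $t:=(1+T)/(1+T_0)$, so that $\theta$ corresponds to $t\frac{d}{dt}$.

The series $h^\sharp\in\OO[[T]]$ has nonzero reduction, and $T_0$ is its only zero in the open unit disc. By Weierstrass preparation, it is a unit times a power of $t-1$. Theorem \ref{thm:Katz} (2) therefore extends to $\widetilde M[1/h]$: if $G\in\widetilde M[1/h]$ has $\p$-integral Fourier coefficients, then $G^\sharp\in\OO((t-1))$.

Let $r\geq1$. Consider the continuous function on $\Z_p$ which equals $n^{-\delta}$ for $p^r\nmid n$ and $0$ for $p^r\mid n$. By Mahler's theorem, there is a polynomial $\varepsilon\in\Q[X]$ which agrees with it modulo $p^{r\delta}\Z_p$ on all of $\Z_p$. Since $a(n)\in n^\delta\OO$, we have
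\[
\varepsilon(n)a(n)\in\OO\qquad\text{and}\qquad a(n)-n^\delta\varepsilon(n)a(n)\in p^{r\delta}\OO
\]
for every $n\in\Z$. Setting $G:=\varepsilon(\theta)F$, we conclude that
\[
G^\sharp\in\OO((t-1))\qquad\text{and}\qquad F^\sharp-\left(t\frac{d}{dt}\right)^{\delta}G^\sharp\in p^{r\delta}\OO((t-1)).
\]
The operator $(t\frac d{dt})^\delta$ maps every power of $t^{p^r}$ into $p^{r\delta}\Z[t]$. Integration by parts hence shows that, for every $\nu\geq0$,
\[
\Res_{t=1}F^\sharp\cdot\left(t^{p^r}-1\right)^\nu\frac{dt}{t}\in p^{r\delta}\OO .
\]
For $\nu<\delta$, we divide by $p^{r\nu}$ and let $r\to\infty$. As a series in $t-1$, the quotient $(t^{p^r}-1)/p^r$ converges coefficientwise to $\log t$, and only finitely many coefficients enter the residue. Thus
\[
\Res_{t=1}F^\sharp\cdot(\log t)^\nu\,\frac{dt}{t}=0\qquad(0\leq\nu<\delta).
\]
Write $e:=\Ep(E,\omega)$ and $\omega_{T_0}=c\omega$. By Theorem \ref{thm:Katz} (1), we have $F^\sharp=c^{-\kappa}\,\TT_eF(c^{-2}\log t)$. It follows that $\Res_{u=0}u^\nu\,\TT_eF(u)\,du=0$ for $0\leq \nu<\delta$, and \eqref{eqn:rho} completes the proof.
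\end{proof}

\section{Poles at supersingular primes}\label{sec:super}

For a CM point, Proposition \ref{prop:ordinary} controls the residue polynomial at $\overline{\tau_0}$. The supersingular primes control it at $\tau_0$.

\begin{proposition}\label{prop:super}
Suppose that the pole $\tau_0$ has order $m<\kappa$ and that $E$ has infinitely many primes of supersingular reduction. Then $\kappa-1-m\geq\delta$.
\end{proposition}

\begin{proof}
Put $b:=\kappa-1-m\geq0$. Choose a supersingular prime $\p$ which is unramified over a prime $p>\kappa+3$ with $p\nmid NS$. We work with $Y_1(N)$ over $\OO$ and let $x$ be a local equation for the section defined by $E$. If $p$ is large enough, then near the reduction of $E$ the form $F$ is $x^{-m}$ times a generator of the line bundle of modular forms of weight $\kappa$. We shall construct an exact differential modulo $p^\delta$ whose residue is $p^b$ times a unit.

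Consider the modular curve which classifies in addition an isogeny $\pi\colon E_1\to E_2$ of degree $p$. We recall its structure at the supersingular point lying over the reduction of $E$ (see Chapters V and VI of \cite{DR} and Chapter 13 of \cite{KM}). The completed local ring is
\[
\mathcal B=\OO[[\xi,\eta]]/(\xi\eta-p).
\]
On the branch $\eta=0$, the isogeny $\pi$ is Frobenius. There the projection to the source of $\pi$ is an isomorphism, and the projection to its target is purely inseparable of degree $p$. On the branch $\xi=0$, the dual isogeny $\widehat\pi$ is Frobenius, and the roles of the projections are reversed. Hence, if $y$ is a local parameter over $\OO$ at the point of $Y_1(N)$ given by the target, then
\begin{equation}\label{eqn:node}
x=u_1\xi+u_2\eta^p,\qquad y=u_3\eta+u_4\xi^p .
\end{equation}
Here and below, the $u_i$ are units of $\mathcal B$. In terms of generators, the map $\widehat\pi^*$ on invariant differentials is multiplication by a divisor of $p=\xi\eta$. It vanishes on the branch $\xi=0$ but not on the other one, and so it is multiplication by $u_5\xi$.

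Choose a meromorphic modular form $g$ of weight $2-\kappa$ on $Y_1(N)_{\OO}$ which is $y^b$ times a generator near the target point. Let $Vg$ be the form whose value at $(\pi,\omega_1)$ is the value of $g$ at the target of $\pi$ with the differential $\widehat\pi^*\omega_1$. Near our point, $Vg$ is $\xi^{\kappa-2}y^b$ times a generator.

We now reduce modulo $p^\delta$ and localize at the generic point of the special fiber of $Y_1(N)$. There we take for $\pi$ the quotient by the canonical subgroup. The form $Vg$ then has the $q$-expansion $g(q^p)$ (see Chapter 3 of \cite{KatzAntwerp}). Since $p^\delta\mid a(n)$ for $p\mid n$, the $q$-expansion of the weight $2$ form $\Psi:=F\cdot Vg$ is supported on exponents prime to $p$. With $J:=(p-1)p^\delta$, we therefore have $\theta^J\Psi=\Psi$ and $E_{p-1}^{p^\delta}=1$ as $q$-series modulo $p^\delta$. On the ordinary locus, $\theta$ acts on modular forms modulo $p^\delta$ and raises the weight by $2$. Thus $E_{p-1}^{-2p^\delta}\theta^{J-1}\Psi$ is a function. By the $q$-expansion principle, its differential is the one which corresponds to $\Psi$ under the Kodaira--Spencer isomorphism.

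We pull this exact differential back to
\[
\mathcal B[1/\xi]/(p^\delta)=(\OO/p^\delta)((\xi)),\qquad\eta=p/\xi,
\]
over which $\ker\pi$ is the canonical subgroup. Its residue is zero. In this ring we have $\eta^p=0$, so that $x=u_1\xi$ by \eqref{eqn:node}. The derivation $\xi\frac{d}{d\xi}$ maps $\mathcal B$ into its maximal ideal, and hence $dx/x=u_6\,d\xi/\xi$. The differential is therefore
\[
u_7\,x^{-m}\xi^{\kappa-2}y^b\,dx=u_8\,(\xi y)^b\,\frac{d\xi}{\xi}=u_8\left(u_3p+u_4\xi^{p+1}\right)^b\frac{d\xi}{\xi}.
\]
When elements of $\mathcal B$ are written as Laurent series in $\xi$, the constant term of a unit is a unit, and that of an element of $\xi^{p+1}\mathcal B$ is divisible by $p^{p+1}$. The residue is thus $p^b$ times a unit of $\OO/p^\delta$. Since it vanishes, we obtain $b\geq\delta$.
\end{proof}

\section{The poles of magnetic modular forms}\label{sec:proofs}

We now combine the last three sections.

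\begin{proof}[Proof of Theorem \ref{thm:poles}]
We begin with three reductions. If $F$ is modular on $\Gamma(N)$, then $F(N\tau)$ is modular on $\Gamma_1(N^2)$, and its residue polynomial at $\tau_0/N$ is $N^{1-\kappa}R_{F,\tau_0}(NX)$. We may hence assume that $F$ is modular on $\Gamma_1(N)$ with $N\geq5$.

Next, we may assume that $\delta\leq\kappa-1$. Indeed, a form of larger depth also has depth $\kappa-1$, and in that case part (2) contradicts $R_{F,\tau_0}\neq0$ for reasons of degree.

Finally, suppose that the pole $\tau_0$ has order $m\geq\kappa$. Choose a meromorphic modular form $G$ of weight $2-\kappa$, defined over a number field, with a pole of order $m-\kappa+1$ at $\tau_0$. The form $\theta^{\kappa-1}G$ is magnetic of depth $\kappa-1$ and has a pole of order $m$. The value $c$ of the modular function $F/\theta^{\kappa-1}G$ at $\tau_0$ is algebraic. Subtracting $c\,\theta^{\kappa-1}G$ from $F$ lowers the order of the pole and preserves both the depth $\delta$ and the residue polynomial. We may therefore assume that $1\leq m<\kappa$.

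Let $(E,\omega)$ and $\rho$ be as in Section \ref{sec:ordinary}. By \eqref{eqn:rhoR}, $\rho$ is a nonzero polynomial over $K$. The curve $E$ has infinitely many primes of good ordinary reduction, by Deuring's criterion if it has complex multiplication and by \cite{Serre72} and Chebotarev's theorem otherwise. By Proposition \ref{prop:ordinary}, there is such a prime for which $\Ep(E,\omega)$ is a root of $\rho$, and hence algebraic. Theorem \ref{thm:trans} now shows that $E$ has complex multiplication. This proves (1).

By \eqref{eqn:CMvalue}, this root is $e^*$, and it has multiplicity at least $\delta$. Thus $(X-\overline{\tau_0})^\delta$ divides $R_{F,\tau_0}$, by \eqref{eqn:rhoR}. Deuring's criterion also provides infinitely many supersingular primes. Hence $(X-\tau_0)^\delta$ divides $R_{F,\tau_0}$, by Proposition \ref{prop:super} and \eqref{eqn:ordR}. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
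Let $Q\in\cA$ have the root $\tau_0\in\HH$. Near $\tau_0$, the difference $f_{k,\cA}-Q(\tau,1)^{-k}$ is holomorphic. The differential $Q(\tau,1)^{-k}(\tau-X)^{2k-2}d\tau$ is regular at $\tau=\infty$, so that its residues at $\tau_0$ and $\overline{\tau_0}$ are opposite. Their common value up to sign is therefore divisible by both $(X-\tau_0)^{k-1}$ and $(X-\overline{\tau_0})^{k-1}$. Together with \eqref{eqn:ordR}, this shows that the residue polynomial of $f_{k,\cA}$ at $\tau_0$ is a nonzero constant multiple of $Q(X,1)^{k-1}$.

The residue polynomials of $F$ have degree at most $2k-2$. By Theorem \ref{thm:poles}, each nonzero one is a constant multiple of $Q(X,1)^{k-1}$ for the corresponding form $Q$. As $F$ has finitely many poles modulo $\SL_2(\Z)$, we can choose the $c_\cA$ so that all residue polynomials of $F_1:=F-\sum_{\cA}c_\cA f_{k,\cA}$ vanish.

If the poles of $F$ have order less than $2k$, then $F_1$ is holomorphic on $\HH$ by \eqref{eqn:ordR}. If in addition $F$ is holomorphic at $i\infty$, then $F_1$ is a cusp form, because $a(0)=0$.

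In general, the principal part of $F_1$ at a point of $\HH$ has no terms of order $-1,\dots,1-2k$. It is hence the image under $\theta^{2k-1}$ of a unique principal part. By uniqueness and Bol's identity, these new principal parts form an $\SL_2(\Z)$-invariant system in weight $2-2k$. Since we allow a pole at $i\infty$, the Riemann--Roch theorem provides a meromorphic modular form $G$ with exactly these principal parts on $\HH$. The form $g:=F_1-\theta^{2k-1}G$ is then weakly holomorphic.
\end{proof}

\end{document}
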